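\documentclass[12pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumerate}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{conj}{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}^2}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\K}{\mathcal{K}}

\title{Self-dual domination of Hitchin representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper compares the length spectra of Hitchin representations of a closed surface group into $\mathrm{PSL}_n(\R)$. Our main result proves a conjecture of Tholozan: every such representation dominates a Hitchin representation into $\mathrm{PSp}(2m,\R)$ if $n=2m$, and into $\mathrm{PSO}(m,m+1)$ if $n=2m+1$. The domination holds for all fundamental weights at once. For the Hilbert length it is uniformly strict, unless the representation is already of this type. The proof realizes each closed geodesic as a periodic totally positive linear system and shows that the dominant poles of its \emph{compound} systems are log-convex along explicit paths of representations. This extends Tholozan's theorem for $n=3$ to every dimension.
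\end{abstract}

\section{Introduction}

Hitchin representations are the deformations in $\mathrm{PSL}_n(\R)$ of the holonomy of a closed hyperbolic surface \cite{hitchin}. They share many features of hyperbolic structures \cite{labourie,fg}. In particular, each of them assigns a length to every closed curve, namely the logarithm of the ratio of the extreme eigenvalues of its holonomy. One representation \emph{dominates} another if it assigns at least the same length to every curve. Domination is useful because it transfers lower bounds on lengths, such as collar inequalities, from a small class of representations to a large one.

Lee and Zhang \cite{leezhang} conjectured that every Hitchin representation dominates a Fuchsian one. Tholozan \cite{tholozan} proved this for $n=3$ and explained that it fails for $n\ge4$. He conjectured that it becomes true if the Fuchsian representations are replaced by the self-dual ones, which preserve a symplectic or a quadratic form. His proof compares the Hilbert and Blaschke metrics of a convex projective surface and is specific to $n=3$. To our knowledge, the conjecture has remained open for every $n\ge 4$.

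We prove it with compound matrices, described in the language of systems theory. Grussler and Sepulchre \cite{gs} express the $k$-positivity of a linear system as the external positivity of $k$ compound systems. The product of the $k$ leading poles then becomes the dominant pole of a system with a nonnegative impulse response. We apply a similar reduction, which has its roots in \cite{gk}, to the periodic linear system that transports a frame along a closed geodesic. The impulse responses of its compound systems are sums of positive monomials in finitely many weights, and so are log-convex when the weights are interpolated geometrically. This has two consequences. First, any two distinct Hitchin representations have a mean whose lengths are uniformly shorter than their average lengths. Second, since a representation and its dual have the same lengths, a representation that cannot be shortened is self-dual.

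Several ingredients come from earlier work. Our weights are a redundant version of the coordinates of Fock and Goncharov \cite{fg} and of Bonahon and Dreyer \cite{bd}, and Lemma~\ref{lem:turn} is a form of the snake calculus of \cite{fg}. The log-convexity of the spectral radius of a nonnegative matrix is due to Kingman \cite{kingman}. For $n=2$, convexity of lengths goes back to Kerckhoff and Wolpert \cite{kerckhoff,wolpert}, and was proved in shear coordinates in \cite{bbfs}. In higher rank, Bridgeman and Labourie \cite{bl} proved convexity along flows that generalize earthquakes. Domination in the opposite direction, of other representations by Hitchin ones, is studied in \cite{daili} with harmonic maps and in \cite{bg} with Fock--Goncharov coordinates.

Section~\ref{sec:prelim} fixes the notation, and Section~\ref{sec:dom} reviews the domination problem and introduces the compound systems. Section~\ref{sec:conv} contains our results on convex interpolation, from which the conjecture is deduced in Section~\ref{sec:dual}. Examples and concluding remarks follow in Sections~\ref{sec:ex} and~\ref{sec:conc}. The longer proofs are collected in the appendix.

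\section{Preliminaries}\label{sec:prelim}

\subsection{Notations}

\subsubsection{Matrices}
Elements of $\PGL_n(\R)$ are represented by matrices with $|\det|=1$, so identities between them hold up to sign. For such a matrix $A$, let $\lambda_1\ge\dots\ge\lambda_n$ be the moduli of its eigenvalues. For $1\le k\le n-1$, we put
\[
\omega_k(A):=\log(\lambda_1\cdots\lambda_k)\ge 0,\qquad
\ell_k(A):=\omega_k(A)+\omega_{n-k}(A)=\sum_{i=1}^k\log\frac{\lambda_i}{\lambda_{n+1-i}} .
\]
The \emph{Hilbert length} is $L:=\ell_1=\log(\lambda_1/\lambda_n)$. The \emph{$k$-th compound} $A_{[k]}$ is the matrix of all $k$-minors of $A$. It satisfies $(AB)_{[k]}=A_{[k]}B_{[k]}$, and its spectral radius is $e^{\omega_k(A)}$. The matrix $J$ is defined on the standard basis by $Je_i:=(-1)^{i-1}e_{n+1-i}$. Note that $J^2=\pm I$, and that conjugation by $J$ reverses a diagonal matrix.

\subsubsection{Functions}
A function $f:[0,1]\to[0,\infty)$ is \emph{log-convex} if it is continuous and
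\[
f((1-\theta)s+\theta t)\le f(s)^{1-\theta}f(t)^\theta\qquad(0<\theta<1).
\]
Such a function is either positive or identically zero. Sums, products and continuous pointwise limits of log-convex functions are log-convex. We call $f$ \emph{log-affine} with \emph{slope} $r$ if $f(t)=f(0)e^{rt}$ and $f(0)>0$.

\begin{lem}\label{lem:fun}
Let $f_1,\dots,f_q$ be positive and log-convex.
\begin{enumerate}[i)]
\item If their product is log-affine, then so is each $f_i$.
\item If their sum is log-affine with slope $r$, then so is each $f_i$.
\item If $f_1$ is not log-affine, then $f_1(1/2)<\sqrt{f_1(0)f_1(1)}$.
\end{enumerate}
\end{lem}
\begin{proof}
The first and third items are properties of the convex functions $\log f_i$. In the second, the convex functions $e^{-rt}f_i(t)$ have a constant sum and are therefore affine. A positive function that is both affine and log-convex is constant.
\end{proof}

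\subsection{Hitchin representations}
Let $S=\Gamma\backslash\HH$ be a closed oriented hyperbolic surface, with $\Gamma\subset\mathrm{PSL}_2(\R)$, and let $|\gamma|$ be the translation length of $\gamma\in\Gamma$. The action on $\mathrm{Sym}^{n-1}\R^2=\R^n$ gives a representation $\rho_F:\Gamma\to\PGL_n(\R)$. The representations obtained in this way from hyperbolic structures on $S$ are called \emph{Fuchsian}.

A representation $\rho:\Gamma\to\PGL_n(\R)$ is \emph{Hitchin} if a conjugate of $\rho$ is joined to $\rho_F$ by a continuous path of representations. The Hitchin representations form a finite union of connected components of $\mathrm{Hom}(\Gamma,\PGL_n(\R))$, and hence a closed set. The \emph{dual} $\rho^*(\gamma):=\rho(\gamma)^{-\mathsf T}$ is again Hitchin, and
\begin{equation}\label{eq:dual}
\omega_k(\rho^*(\gamma))=\omega_{n-k}(\rho(\gamma)).
\end{equation}
We call $\rho$ \emph{self-dual} if it is conjugate to $\rho^*$. The following result is taken from \cite[Theorems 1.4, 1.5 and 4.1]{labourie}; see also \cite{fg,bd}.

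\begin{prop}\label{prop:lab}
Let $\rho$ be Hitchin. For $\gamma\ne1$, the element $\rho(\gamma)$ is represented by a matrix with $n$ distinct positive eigenvalues. If $x\in\partial\HH$ is the attracting fixed point of $\gamma$, let $\xi^i(x)$ be the span of the eigenvectors of the $i$ largest ones. Then, for any three distinct fixed points $x,y,z$ and $a+b+c=n$,
\[
\xi^a(x)\oplus\xi^b(y)\oplus\xi^c(z)=\R^n .
\]
\end{prop}

The flag $\xi(x)$ depends continuously on $\rho$, and $\xi(\gamma x)=\rho(\gamma)\xi(x)$. Applying Proposition~\ref{prop:lab} to $\rho^*$ gives
\begin{equation}\label{eq:generic}
\dim\big(\xi^{n-a}(x)\cap\xi^{n-b}(y)\cap\xi^{n-c}(z)\big)=n-a-b-c\qquad(a+b+c\le n).
\end{equation}
Moreover, \emph{only the identity of $\PGL_n(\R)$ fixes three such flags}. Indeed, an element that fixes $\xi(x)$ and $\xi(y)$ is diagonal in a basis in which no coordinate of the line $\xi^1(z)$ vanishes.

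\subsection{Spiraling laminations}
Cut $S$ into pairs of pants along closed geodesics. Then cut each pair of pants into two ideal triangles, along three geodesics that spiral onto its boundary. The result is a \emph{spiraling lamination}; see, e.g., \cite{bd}. We always work with its lift to $\HH$.

The lifts of the pants curves are the \emph{closed leaves}, and the other leaves are \emph{open}. All their endpoints are fixed points of elements of $\Gamma$, and distinct closed leaves have no common endpoint. The closed leaves cut $\HH$ into \emph{cells}, which are arranged in a tree. The triangles of each cell are also arranged in a tree. On each side of a closed leaf $C$, the open leaves that end at a certain endpoint of $C$ form a \emph{fan}. The fan is invariant under the cyclic stabilizer of $C$ and converges to $C$ in one direction.

A \emph{gate} $g$ is an open leaf with a direction of crossing, and $\bar g$ is the reversed gate. A gate has a left and a right endpoint, and it leads into exactly one triangle. A passage through a triangle is a \emph{left} or a \emph{right turn}, according to which endpoint is kept.

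A \emph{frame} is a basis $F=(F_1,\dots,F_n)$ of $\R^n$ up to a common factor, that is, an element of $\PGL_n(\R)$. It is \emph{adapted} to a directed crossing of a leaf with left endpoint $x$ and right endpoint $y$ if $F_i\in\xi^i(x)\cap\xi^{n+1-i}(y)$ for all $i$.

\section{The Domination Property}\label{sec:dom}
We say that $\rho$ \emph{dominates} $j$ if $L(j(\gamma))\le L(\rho(\gamma))$ for all $\gamma\in\Gamma$. We first recall the known case and the conjecture, and then introduce our main tool.

\subsection{Dimension three}
\begin{prop}[\cite{tholozan}]\label{prop:thol}
Let $n=3$ and let $\rho$ be Hitchin but not Fuchsian. Then there are a Fuchsian representation $j$ and $\kappa<1$ such that $L(j(\gamma))\le\kappa L(\rho(\gamma))$ for all $\gamma\in\Gamma$.
\end{prop}
This result is not used in our proofs. It will be recovered as a special case.

\subsection{Higher dimensions}
In Hitchin's parametrization by holomorphic differentials \cite{hitchin}, duality changes the sign of the differentials of odd degree. The self-dual Hitchin representations are thus the Hitchin representations into $\mathrm{PSp}(2m,\R)$ for $n=2m$, and into $\mathrm{PSO}(m,m+1)$ for $n=2m+1$. For $n=3$ they are the Fuchsian ones, while for $n\ge4$ they form a larger class.

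\begin{conj}[\cite{tholozan}]\label{conj}
Every Hitchin representation into $\mathrm{PSL}_{2m}(\R)$, respectively $\mathrm{PSL}_{2m+1}(\R)$, dominates a Hitchin representation into $\mathrm{PSp}(2m,\R)$, respectively $\mathrm{PSO}(m,m+1)$.
\end{conj}

\subsection{Log-convex compound systems}
As in \cite{gs}, we study the $k$ leading poles of a system with state matrix $A$ through a compound system with state matrix $A_{[k]}$. We use the vector of ones as its input and output vector, so that its impulse response is $\mathbf 1^{\mathsf T}A_{[k]}^{\,\tau}\mathbf 1$, $\tau\ge0$. If $A_{[k]}$ is nonnegative, this system is externally positive and
\begin{equation}\label{eq:pole}
\omega_k(A)=\lim_{\tau\to\infty}\frac1\tau\log\big(\mathbf 1^{\mathsf T}A_{[k]}^{\,\tau}\mathbf 1\big).
\end{equation}

\begin{defn}
$\K$ is the class of families $M_t\in\mathrm{SL}_n(\R)$, $0\le t\le1$, all of whose minors are log-convex functions of $t$. A family in $\PGL_n(\R)$ belongs to $\K$ if it is represented by such a family. Its \emph{entries} are then those of this representative.
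\end{defn}

\begin{lem}\label{lem:K}
The following hold.
\begin{enumerate}[i)]
\item $\K$ contains, after normalization of the determinant, every bidiagonal family with log-affine diagonal entries whose other entries are log-affine or zero.
\item $\K$ is closed under products, under continuous pointwise limits, and under the map $M\mapsto J^{-1}M^{-1}J$.
\item If $M\in\K$, then $t\mapsto\omega_k(M_t)$ is convex for every $k$.
\end{enumerate}
\end{lem}
\begin{proof}
A minor of a bidiagonal matrix is zero or a product of entries, and its determinant is log-affine here. This gives the first item. Products are handled by the Cauchy--Binet formula, and limits are immediate. By Jacobi's formula for the minors of an inverse, each minor of $J^{-1}M^{-1}J$ is a minor of $M$. Finally, the impulse responses in \eqref{eq:pole} are log-convex in $t$ by the second item, so the limit is convex.
\end{proof}

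\section{Convex interpolation}\label{sec:conv}
This section shows that Hitchin representations can be averaged without exceeding the average of their lengths. We state the two results first.

\begin{thm}\label{thm:conv}
Let $\rho_0,\rho_1$ be Hitchin. Up to conjugation, they are joined by a continuous path $\rho_t$ of Hitchin representations such that $t\mapsto\omega_k(\rho_t(\gamma))$ is convex for all $\gamma\in\Gamma$ and all $k$.
\end{thm}

By induction, for any Hitchin representations $\sigma_1,\dots,\sigma_q$ there is a Hitchin representation $\sigma$ with
\begin{equation}\label{eq:avg}
\omega_k(\sigma(\gamma))\le\frac1q\sum_{i=1}^q\omega_k(\sigma_i(\gamma))\qquad\text{for all }\gamma\text{ and }k.
\end{equation}
Each spiraling lamination gives a path as in Theorem~\ref{thm:conv}. Along this path, the lengths of its closed leaves are affine. Combining several laminations makes the inequality strict for all curves at once.

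\begin{thm}\label{thm:strict}
Let $\rho_0,\rho_1$ be Hitchin and not conjugate. Then there are a Hitchin representation $\sigma$ and $\varepsilon>0$ such that, for all $\gamma\in\Gamma$ and all $k$,
\begin{align*}
\omega_k(\sigma(\gamma))&\le\tfrac12\big(\omega_k(\rho_0(\gamma))+\omega_k(\rho_1(\gamma))\big),\\
\omega_1(\sigma(\gamma))&\le\tfrac12\big(\omega_1(\rho_0(\gamma))+\omega_1(\rho_1(\gamma))\big)-\varepsilon|\gamma| .
\end{align*}
\end{thm}

The rest of the section constructs the paths. Theorem~\ref{thm:strict} is proved in Appendix~\ref{app:strict}.

\subsection{Positive triangles}
A \emph{positive triangle} is a family of vectors $v_{abc}\in\R^n$, indexed by nonnegative integers with $a+b+c=n-1$, such that the vectors $v_{ab0}$ form a basis and
\begin{equation}\label{eq:rel}
\alpha_{abc}\,v_{a+1,b,c}+\beta_{abc}\,v_{a,b+1,c}+\mu_{abc}\,v_{a,b,c+1}=0\qquad(a+b+c=n-2)
\end{equation}
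with positive weights $\alpha_{abc},\beta_{abc},\mu_{abc}$. Any positive weights determine such a family up to a linear automorphism, by recursion on $c$. Its three \emph{sides} are
\[
F^1:=(v_{n-i,i-1,0})_{i=1}^n,\qquad F^2:=(v_{0,n-i,i-1})_{i=1}^n,\qquad F^3:=(v_{i-1,0,n-i})_{i=1}^n .
\]

\begin{lem}\label{lem:turn}
The matrix $(F^1)^{-1}F^3J$ is a product of $n-1$ invertible upper bidiagonal matrices, whose nonzero entries are $1$ or prescribed ratios of two weights. All its entries on and above the diagonal are positive. The same holds for $(-1)^{n-1}(F^1)^{-1}F^2J$, with ``lower'' and ``below''. Both statements remain true if the three sides are permuted cyclically.
\end{lem}
\begin{proof}
Put $w_{abc}:=(-1)^cv_{abc}$. By \eqref{eq:rel},
\begin{equation}\label{eq:w}
w_{a,b,c+1}=\frac{\alpha_{abc}}{\mu_{abc}}\,w_{a+1,b,c}+\frac{\beta_{abc}}{\mu_{abc}}\,w_{a,b+1,c}.
\end{equation}
For $0\le c\le n-1$, let $W^c$ have $i$-th column $w_{n-i,0,i-1}$ if $i\le c+1$, and $w_{n-i,i-c-1,c}$ if $i\ge c+1$. Then $W^0=F^1$ and $W^{n-1}=F^3J$. The matrix $W^{c+1}$ has the same first $c+1$ columns as $W^c$. By \eqref{eq:w}, each later column $i$ is a positive combination of the columns $i-1$ and $i$ of $W^c$. This gives the factorization. Iterating \eqref{eq:w} also shows that $w_{n-i,0,i-1}$ involves each of the first $i$ columns of $F^1$.

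The columns of $(-1)^{n-1}F^2J$ are $w_{0,i-1,n-i}$. The second claim thus follows by exchanging $a$ and $b$ and reversing the order of the columns. In particular, all three sides are bases, so the definition of a positive triangle is cyclically symmetric.
\end{proof}

\subsection{Realization of transfer systems}
Fix a spiraling lamination. A \emph{transfer system} assigns an element $M(g,g')\in\PGL_n(\R)$ to each pair of gates, such that
\[
M(g,g')M(g',g'')=M(g,g''),\qquad M(\gamma g,\gamma g')=M(g,g')\quad(\gamma\in\Gamma).
\]
For a base gate $g_0$, the map $\gamma\mapsto M(g_0,\gamma g_0)$ is a representation, the \emph{holonomy} of $M$. Its value at $\gamma$ is conjugate to $M(g,\gamma g)$ for every gate $g$.

We describe transfer systems by three rules. Each rule is imposed on one representative of each $\Gamma$-orbit, and is extended by invariance.

\medskip\noindent\textbf{(R1) Triangles.} Let a triangle have vertices $x,y,z$ in counterclockwise order, and let $g^1,g^2,g^3$ be the gates that lead into it through $xy$, $yz$, $zx$. Then $M(g^i,g^l)=(F^i)^{-1}F^l$, where $F^1,F^2,F^3$ are the sides of a positive triangle.

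\medskip\noindent\textbf{(R2) Open leaves.} $M(g,\bar g)=JD_g$, where $D_g$ is positive and diagonal. This is imposed for one of the two directions of the leaf. The inverse $M(\bar g,g)$ then has the same form.

\medskip
These two rules determine $M$ within each cell. By Lemma~\ref{lem:turn}, the matrix of a left turn is upper triangular, that of a right turn is lower triangular, and all their other entries are positive.

Now let $C$ be a closed leaf. Let $g$ be a gate of one of its fans, directed towards $C$, and let $\gamma$ be the generator of the stabilizer of $C$ that moves $g$ towards $C$. Then $\Phi:=M(g,\gamma g)$ is a product of turns to one side. Hence it is triangular, with a positive diagonal $\Lambda$. We require that
\begin{equation}\label{eq:mono}
\Lambda\text{ is strictly increasing for left turns, and strictly decreasing for right turns.}
\end{equation}
Write $\Phi=U\Lambda U^{-1}$ with $U$ unitriangular. By \eqref{eq:mono}, $\Lambda^mU^{-1}\Lambda^{-m}\to I$, and so
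\begin{equation}\label{eq:U}
U=\lim_{m\to\infty}\Phi^m\Lambda^{-m}.
\end{equation}
Let $h$ be a gate of the other fan of $C$, also directed towards $C$, and let $V$ be the corresponding unitriangular matrix.

\medskip\noindent\textbf{(R3) Closed leaves.} $M(g,h)=UD_CJV^{-1}$, where $D_C$ is positive and diagonal.

\medskip
The \emph{weights} of the system are the finitely many positive numbers in \eqref{eq:rel}, $D_g$ and $D_C$. The next two results are proved in Appendices~\ref{app:real} and~\ref{app:int}.

\begin{prop}\label{prop:real}
Let $\rho$ be Hitchin. There are adapted frames $F(g)$, with $F(\gamma g)=\rho(\gamma)F(g)$, such that the transfer system $M(g,g'):=F(g)^{-1}F(g')$ satisfies \eqref{eq:mono} and \textup{(R1)--(R3)}. Its holonomy is conjugate to $\rho$.
\end{prop}

\begin{prop}\label{prop:int}
Let $M_0,M_1$ be the systems given by Proposition~\ref{prop:real} for $\rho_0,\rho_1$. Replace each pair of corresponding weights $u_0,u_1$ by $u_0^{1-t}u_1^t$.
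\begin{enumerate}[i)]
\item The rules \textup{(R1)--(R3)} define a transfer system $M_t$ that is continuous in $t\in[0,1]$.
\item If a directed geodesic crosses first $g$ and then $g'$, both in their directions, then $M_t(g,g')\in\K$.
\item If it crosses at least two closed leaves in between, then all entries of $M_t(g,g')$ are positive.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:conv}]
Let $\rho_t$ be the holonomy of $M_t$. It is Hitchin, because it is a continuous deformation of a conjugate of $\rho_0$. Let $\gamma\neq1$. If the axis of $\gamma$ is a closed leaf, then $\rho_t(\gamma)$ is conjugate to a power of a diagonal matrix $\Lambda_t$ as in \eqref{eq:mono}. The entries of $\Lambda_t$ are log-affine by Lemma~\ref{lem:turn}. Otherwise, the axis crosses a gate $g$ and later the gate $\gamma g$, and $\rho_t(\gamma)$ is conjugate to $M_t(g,\gamma g)$. In both cases $\rho_t(\gamma)$ is conjugate to a family in $\K$, and Lemma~\ref{lem:K} applies.
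\end{proof}

\section{Self-dual domination}\label{sec:dual}
We can now state our main result. The case $k=1$ of \eqref{eq:main} is Conjecture~\ref{conj}.

\begin{thm}\label{thm:main}
For every Hitchin representation $\rho:\Gamma\to\PGL_n(\R)$, there is a self-dual Hitchin representation $j$ such that
\begin{equation}\label{eq:main}
\ell_k(j(\gamma))\le\ell_k(\rho(\gamma))\qquad\text{for all }\gamma\in\Gamma\text{ and }1\le k\le n-1 .
\end{equation}
It preserves a symplectic form if $n=2m$, and a quadratic form of signature $(m,m+1)$ if $n=2m+1$. If $\rho$ is not self-dual, then $j$ can be chosen so that, in addition,
\[
L(j(\gamma))\le\kappa\,L(\rho(\gamma))\qquad\text{for some }\kappa<1\text{ and all }\gamma\in\Gamma .
\]
\end{thm}

The mechanism is the following. Suppose that a Hitchin representation $j$ is not self-dual, and apply Theorem~\ref{thm:strict} to $j$ and $j^*$. By \eqref{eq:dual}, both $\omega_k(\sigma(\gamma))$ and $\omega_{n-k}(\sigma(\gamma))$ are at most $\frac12\ell_k(j(\gamma))$. Hence
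\begin{equation}\label{eq:short}
\ell_k(\sigma(\gamma))\le\ell_k(j(\gamma)),\qquad L(\sigma(\gamma))\le L(j(\gamma))-\varepsilon|\gamma|
\end{equation}
for all $\gamma$ and $k$. It therefore suffices to minimize the length of a single curve among the representations that satisfy \eqref{eq:main}. This is carried out in Appendix~\ref{app:main}.

\section{Examples}\label{sec:ex}

\subsection{Two turns}
For $n=2$, a left turn followed by a right turn may give the matrix
\[
A(u)=\begin{pmatrix}1&1\\0&1\end{pmatrix}\begin{pmatrix}u&0\\0&u^{-1}\end{pmatrix}\begin{pmatrix}1&0\\1&1\end{pmatrix},\qquad \operatorname{tr}A(u)=u+\frac2u .
\]
The weights $u=1$ and $u=2$ both give trace $3$, and hence the same length. Their geometric mean gives trace $2\sqrt2<3$. The gain occurs because the two terms of the trace have different slopes. The proof of Theorem~\ref{thm:strict} shows that, for a suitable lamination, this happens along every geodesic ray.

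\subsection{Collars and entropy}
For $n=3$, Theorem~\ref{thm:main} gives a proof of Proposition~\ref{prop:thol} that uses no affine spheres. For general $n$, it shows that every lower bound on an increasing function of the lengths extends from the self-dual representations to all Hitchin representations. In particular, the optimal collar inequality for $L$ is the same for both classes. Likewise, consider the entropy
\[
h(\rho):=\limsup_{T\to\infty}\frac1T\log\#\{\text{conjugacy classes }[\gamma]:L(\rho(\gamma))\le T\}.
\]
If $\rho$ is not self-dual, then $h(\rho)\le\kappa\,h(j)$ for a self-dual $j$ and some $\kappa<1$.

\subsection{Length minimizers}
Let $\gamma_1,\dots,\gamma_q\ne1$ and $c_1,\dots,c_q>0$. By Theorem~\ref{thm:strict}, the function $\rho\mapsto\sum_ic_iL(\rho(\gamma_i))$ has at most one minimizer among the Hitchin representations, up to conjugation. The function is invariant under duality, so a minimizer is self-dual. For $n=2$, this uniqueness is part of Kerckhoff's solution of the Nielsen problem \cite{kerckhoff}.

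\section{Conclusion}\label{sec:conc}
We have shown that every Hitchin representation of a closed surface group dominates a symplectic or orthogonal one. The passage to compound systems turns each partial product of eigenvalues into the growth rate of a nonnegative impulse response, to which the Cauchy--Schwarz inequality applies.

The uniform gap in Theorem~\ref{thm:main} is established only for the Hilbert length, and we have not decided whether it holds for the other lengths $\ell_k$. It would also be of interest to treat the remaining diagram automorphisms of split real groups, and surfaces with boundary.

\appendix
\section*{Appendix}

\section{Proof of Proposition~\ref{prop:real}}\label{app:real}
After a conjugation, there is a path $\sigma_s$, $0\le s\le1$, of Hitchin representations from $\rho_F$ to $\rho$. We check the signs of the weights at $s=0$, and show that no weight vanishes along the path.

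\medskip\noindent\emph{The Fuchsian case.}
Identify $\partial\HH$ with the projective line, and let $e_x\in\R^2$ span $x$. For $\rho_F$, the space $\xi^{n-a}(x)$ consists of the elements of $\mathrm{Sym}^{n-1}\R^2$ that are divisible by $e_x^a$. Consider a directed crossing of a geodesic with left endpoint $x$ and right endpoint $y$. Choose the signs of $e_x,e_y$ so that their positive combinations span the boundary points lying ahead. Call a frame \emph{standard} for this crossing if it is represented by positive multiples of $e_x^{n-i}e_y^{i-1}$, $i=1,\dots,n$. The following facts are immediate.
\begin{enumerate}[(a)]
\item Two standard frames for one crossing differ by a positive diagonal matrix.
\item If $F$ is standard, then $FJ$ is standard for the reversed crossing, which corresponds to the pair $(e_y,-e_x)$.
\item Standard frames remain standard under the action of $\Gamma$, and under nonsingular limits along converging geodesics.
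\end{enumerate}
For a triangle with vertices $x,y,z$, choose $e_x+e_y+e_z=0$ and put $v_{abc}:=e_x^ae_y^be_z^c$. Then \eqref{eq:rel} holds with all weights equal to $1$. The three sides are standard for the three gates that lead into the triangle.

\medskip\noindent\emph{Triangles.}
By \eqref{eq:generic}, for $a+b+c=n-1$ the space $\xi^{n-a}(x)\cap\xi^{n-b}(y)\cap\xi^{n-c}(z)$ of $\sigma_s$ is a line, and it is continuous in $s$. For one triangle in each orbit, extend $v_{abc}$ to a continuous nonzero vector in this line. The three vectors in \eqref{eq:rel} lie in a common plane and are pairwise independent, again by \eqref{eq:generic}. They therefore satisfy a unique relation with $\mu_{abc}=1$. Its coefficients are continuous and nonzero, hence positive.

Define $F(g^i):=F^i$. Since $\Gamma$ acts freely on the triangles, we can extend this by $F(\gamma g):=\sigma_s(\gamma)F(g)$. The frames are adapted, and (R1) holds.

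\medskip\noindent\emph{Open leaves.}
The frames $F(\bar g)$ and $F(g)J$ are both adapted to $\bar g$. They thus differ by an invertible diagonal matrix, which is continuous in $s$. At $s=0$ it is positive by (a)--(c), and so it remains positive. This is (R2).

\medskip\noindent\emph{Closed leaves.}
With the notation of \eqref{eq:mono}, we have $\Phi=F(g)^{-1}\sigma_s(\gamma)F(g)$. The common endpoint $x$ of $g$ and $C$ is the repelling fixed point of $\gamma$. Hence $\xi^i(x)$ is spanned by the eigenvectors of the $i$ smallest eigenvalues of $\sigma_s(\gamma)$. This space is spanned by the first $i$ columns of $F(g)$ if $x$ is the left endpoint, and by the last $i$ columns otherwise. This gives \eqref{eq:mono}.

It follows that $F(g)U$ is an eigenbasis adapted to $C$, crossed in the direction of $g$. Likewise, $F(h)V$ is adapted to the opposite crossing. Therefore $F(h)V=F(g)UD_CJ$, where $D_C$ is invertible, diagonal and continuous in $s$. At $s=0$, the frame $F(g)U=\lim_mF(\gamma^mg)\Lambda^{-m}$ is standard by (c), and so is $F(h)V$. Thus $D_C$ is positive at $s=0$, and hence for all $s$. This is (R3).

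Finally, $M(g_0,\gamma g_0)=F(g_0)^{-1}\rho(\gamma)F(g_0)$ at $s=1$. \qed

\section{Proof of Proposition~\ref{prop:int}}\label{app:int}
\emph{Within a cell.}
The triangles of a cell form a tree. Hence (R1) and (R2) define $M_t$ uniquely for all pairs of gates in one cell, and this definition is $\Gamma$-invariant. By Lemmas~\ref{lem:K} and~\ref{lem:turn}, the matrix of each turn belongs to $\K$ and has a log-affine diagonal.

\medskip\noindent\emph{Across a closed leaf.}
Let $C,g,h,\gamma$ be as in (R3). The diagonal $\Lambda_t$ of $\Phi_t$ is log-affine. Since \eqref{eq:mono} holds for $t=0,1$, it holds for all $t$. Thus $U_t$ is defined and continuous, and $U_t\in\K$ by \eqref{eq:U}. The same is true of $V_t$. Dropping the index $t$, we have
\[
M(g,\gamma^mg)=U\Lambda^mU^{-1},\qquad M(h,\gamma^mh)=V\tilde\Lambda^mV^{-1}\qquad(m\in\mathbb Z),
\]
where $\Lambda$ and $\tilde\Lambda$ are diagonal and log-affine, with determinant $1$.

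For $t=0,1$ we are given a transfer system, so $M(g,\gamma g)M(g,h)=M(g,h)M(h,\gamma h)$. By (R3), this means $\tilde\Lambda=J^{-1}\Lambda J$. Both sides are log-affine, so this identity holds for all $t$. Consequently, (R3) extends $M_t$ to the two cells adjacent to $C$, with
\begin{equation}\label{eq:cross}
M(\gamma^mg,\gamma^{m'}h)=U\Lambda^{m'-m}D_CJV^{-1}.
\end{equation}
The case $m=m'$ shows that this extension is invariant under the stabilizer of $C$. It can therefore be translated consistently to the whole orbit of $C$. As the cells form a tree, there is a unique extension to all pairs of gates. It is $\Gamma$-invariant and continuous in $t$, which proves i).

\medskip\noindent\emph{Along a geodesic.}
By \eqref{eq:cross} and (R2),
\begin{equation}\label{eq:cross2}
M(\gamma^mg,\gamma^{m'}\bar h)=U\,\Lambda^{m'-m}D_C\,(J^{-1}V^{-1}J)\,D_h .
\end{equation}
This family belongs to $\K$ by Lemma~\ref{lem:K}, and its diagonal entries are positive. The crossing in the opposite direction has the same form.

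A geodesic segment between two gates crosses finitely many closed leaves. Near each of them it crosses all sufficiently close leaves of both fans. Its transfer matrix is therefore a finite product of turns and of matrices of the form \eqref{eq:cross2}. This proves ii).

Between two consecutive closed leaves, the segment turns both left and right. Otherwise, all open leaves crossed there would share an endpoint, which would be a common endpoint of the two closed leaves. We may choose the product so that it contains both turns. All factors are nonnegative with positive diagonals. A left turn has a positive first row and last column, and a right turn has a positive first column and last row. Hence the product is positive, which proves iii). \qed

\section{Proof of Theorem~\ref{thm:strict}}\label{app:strict}
For each spiraling lamination, fix a family $M_t$ as in Proposition~\ref{prop:int}. We write $F_0,F_1$ and $\xi_0,\xi_1$ for the frames and flags of $\rho_0,\rho_1$.

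Call a pair of gates $(g,g')$, crossed in this order by a geodesic, \emph{strict} if all entries of $M_t(g,g')$ are positive and none is log-affine. By Lemma~\ref{lem:fun}, there is then a $\kappa<1$ such that $X_t:=M_t(g,g')$ satisfies
\begin{equation}\label{eq:kappa}
(X_{1/2})_{il}\le\kappa\sqrt{(X_0)_{il}(X_1)_{il}}\qquad\text{for all }i,l .
\end{equation}

\begin{lem}\label{lem:ray}
If $\rho_0$ and $\rho_1$ are not conjugate, then every geodesic ray in $\HH$ crosses a strict pair of some spiraling lamination.
\end{lem}
\begin{proof}
Suppose that some ray does not. There are two separating simple closed geodesics that cut $S$ into discs, for instance any one and its image under a high power of a pseudo-Anosov map. The ray crosses the lifts of one of them, say $\zeta$, at infinitely many times $0<\tau_1<\tau_2<\cdots$. Let $C$ be the lift crossed at time $\tau_3$.

Call a lamination \emph{admissible} if $\zeta$ is one of its pants curves and if, in both adjacent pairs of pants, all three open leaves have an end that spirals onto $\zeta$. This is achieved with one leaf from $\zeta$ to itself and one leaf from $\zeta$ to each of the other two boundary curves. The choices on the two sides of $\zeta$ are independent.

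\medskip\noindent\emph{Step 1: the flags along the fans of $C$ agree.}
Fix an admissible lamination. Choose gates $g_-$, $g$, $g_+$ that are crossed before $\tau_1$, between $\tau_2$ and $\tau_3$, and after $\tau_5$, respectively. Let $g'$ be any gate crossed after $g$ and before $\tau_4$, and write
\[
M_t(g_-,g_+)=PXY,\qquad P:=M_t(g_-,g),\quad X:=M_t(g,g'),\quad Y:=M_t(g',g_+).
\]
By Proposition~\ref{prop:int}, these families belong to $\K$, and $P$, $Y$ and $PXY$ have positive entries. The pair $(g_-,g_+)$ is not strict. Hence some entry $(a,b)$ of $M_t(g_-,g_+)$ is log-affine, with slope $r$ say.

This entry equals $\sum_{i,l}P_{ai}X_{il}Y_{lb}$. By Lemma~\ref{lem:fun}, whenever $X_{il}\ne0$, the three factors are log-affine and their slopes add up to $r$. Therefore
\[
M_1(g,g')=E\,M_0(g,g')\,E_{g'},
\]
where $E$ and $E_{g'}$ are positive and diagonal. Here $E_{ii}=e^{r}P_{ai}(0)/P_{ai}(1)$ does not depend on $g'$. The element $G:=F_1(g)EF_0(g)^{-1}$ thus satisfies $GF_0(g')=F_1(g')E_{g'}^{-1}$. Since the frames are adapted,
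\begin{equation}\label{eq:match}
G\xi_0(x)=\xi_1(x)
\end{equation}
holds at both endpoints $x$ of every such $g'$.

Call a triangle \emph{matched} if \eqref{eq:match} holds at its three vertices. We have shown that, in both fans of $C$, the triangles on either side of each leaf sufficiently close to $C$ are matched.

\medskip\noindent\emph{Step 2: the two pants groups agree.}
Let $H$ be the subgroup of all $\eta\in\Gamma$ with $G\rho_0(\eta)G^{-1}=\rho_1(\eta)$. It preserves the set of matched triangles. Conversely, if $T$ and $\eta T$ are matched, then $\rho_1(\eta)^{-1}G\rho_0(\eta)$ and $G$ agree on the three flags of $T$. They are then equal, so $\eta\in H$.

Now let $T,T'$ be adjacent triangles in a cell bordering $C$, with $T$ matched. By admissibility, their common leaf has translates in the fan of $C$ that are arbitrarily close to $C$. Hence $\eta T$ and $\eta T'$ are matched for some $\eta\in\Gamma$. It follows that $\eta\in H$, and so $T'$ is matched. By connectedness, all triangles of the cell are matched. Thus $H$ contains the stabilizers of both cells bordering $C$.

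\medskip\noindent\emph{Step 3: varying the lamination.}
The element $G$ is determined by any one matched triangle. Two admissible laminations that agree on one side of $\zeta$ therefore give the same $G$. Changing one side at a time, we see that $G$ and $H$ do not depend on the admissible lamination.

Take a base point on $\zeta$, lifted to $C$. The group $\Gamma$ is generated by simple nonseparating loops that lie on one side of $\zeta$. For each such loop $\eta$, a neighbourhood of $\zeta\cup\eta$ on that side is a pair of pants. Its other two boundary curves are nonseparating, and hence essential. After straightening, it is part of an admissible lamination in which $\eta$ stabilizes a cell bordering $C$. By Step~2, $\eta\in H$. Thus $H=\Gamma$, which contradicts our assumption on $\rho_0$ and $\rho_1$.
\end{proof}

We now prove the theorem. Crossing two given gates in order, within a given open time interval, is an open condition on the initial vector of a ray. The unit tangent bundle of $S$ is compact, and $M_t$ is $\Gamma$-invariant. Lemma~\ref{lem:ray} therefore provides finitely many laminations $\mathcal L_1,\dots,\mathcal L_q$ and constants $R>0$ and $\kappa<1$ with the following property. Every geodesic segment of length $R$ crosses, in its interior, a pair of gates of some $\mathcal L_i$ that satisfies \eqref{eq:kappa}. Let $\sigma_i$ be the holonomy of $M_{1/2}$ for $\mathcal L_i$.

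Fix $\gamma\ne1$ and $N\ge1$, and put $\bar\omega:=\frac12(\omega_1(\rho_0(\gamma))+\omega_1(\rho_1(\gamma)))$. A segment of length $N|\gamma|$ on the axis of $\gamma$ contains $\lfloor N|\gamma|/R\rfloor$ consecutive subsegments of length $R$. Assign to each of them one pair as above. If $m_i$ of these pairs belong to $\mathcal L_i$, then $\sum_im_i\ge N|\gamma|/R-1$. We claim that
\begin{equation}\label{eq:gain}
(N+1)\,\omega_1(\sigma_i(\gamma))\le(N+1)\,\bar\omega+m_i\log\kappa .
\end{equation}

If $m_i=0$, this is the convexity in Theorem~\ref{thm:conv}. Otherwise, the axis crosses gates of $\mathcal L_i$ periodically, and we can choose one, $g$, such that the segment lies between $g$ and $\gamma^{N+1}g$. The family $M_t(g,\gamma^{N+1}g)$ is a product of families in $\K$. Of these, $m_i$ satisfy \eqref{eq:kappa}, and the others satisfy it with constant $1$. By the Cauchy--Schwarz inequality, the constants in \eqref{eq:kappa} multiply under matrix products. Hence the $\tau$-th power of $M_t(g,\gamma^{N+1}g)$ satisfies \eqref{eq:kappa} with constant $\kappa^{m_i\tau}$. Summing over the entries, using the Cauchy--Schwarz inequality once more and applying \eqref{eq:pole} gives \eqref{eq:gain}.

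Summing \eqref{eq:gain} over $i$ and letting $N\to\infty$, we obtain
\[
\frac1q\sum_{i=1}^q\omega_1(\sigma_i(\gamma))\le\bar\omega-\varepsilon|\gamma|,\qquad\varepsilon:=\frac{\log(1/\kappa)}{qR}.
\]
Each $\sigma_i$ also satisfies the first inequality of the theorem. The representation $\sigma$ in \eqref{eq:avg} therefore satisfies both. \qed

\section{Proof of Theorem~\ref{thm:main}}\label{app:main}
\emph{Existence of a minimizer.}
Let $\mathcal D$ be the set of Hitchin representations $j$ that satisfy \eqref{eq:main}. It is closed, invariant under conjugation, and contains $\rho$. We show that every sequence $(j_p)$ in $\mathcal D$ has, up to conjugation, a convergent subsequence.

Let $A_{p,1},\dots,A_{p,d}$ represent the images under $j_p$ of fixed generators of $\Gamma$. Conjugate $j_p$ so that $N_p:=\max_i\|A_{p,i}\|$ is at most twice its infimum over all conjugates. This infimum is at least $1$. Suppose that $N_p\to\infty$ along a subsequence. We may assume that $A_{p,i}/N_p\to B_i$ for each $i$. For every $\gamma$, we have $\omega_1(j_p(\gamma))\le L(\rho(\gamma))$. Hence every product of the $B_i$ has spectral radius zero.

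By Levitzki's theorem, a semigroup of nilpotent matrices is simultaneously strictly triangularizable \cite{rr}. One conjugation therefore makes all $\|B_i\|$ smaller than $1/4$. For large $p$, the same conjugation reduces $N_p$ by a factor larger than two, which is a contradiction. So $N_p$ is bounded, and the claim follows.

Fix $\gamma_0\ne1$. By the above, $j\mapsto L(j(\gamma_0))$ attains its minimum on $\mathcal D$. A minimizer $j$ is self-dual, since otherwise \eqref{eq:short} would give an element of $\mathcal D$ with a smaller value.

\medskip\noindent\emph{The uniform gap.}
If $\rho$ is not self-dual, apply \eqref{eq:short} with $\rho$ in place of $j$. Then apply the first part of the proof to the resulting $\sigma$. This gives a self-dual $j\in\mathcal D$ with $L(j(\gamma))\le L(\rho(\gamma))-\varepsilon|\gamma|$. Every $\gamma$ is conjugate to a word of length $O(|\gamma|)$ in the generators. Hence $L(\rho(\gamma))\le c|\gamma|$ for a constant $c>\varepsilon$, and we may take $\kappa=1-\varepsilon/c$.

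\medskip\noindent\emph{The invariant form.}
Represent each $j(\gamma)$ by the matrix $A$ with positive eigenvalues and determinant $1$. Self-duality gives an invertible $B$, independent of $\gamma$, with $BAB^{-1}=\pm A^{-\mathsf T}$. The sign is $+$ because the eigenvalues are positive, so $A^{\mathsf T}BA=B$. The matrix $B^{-1}B^{\mathsf T}$ commutes with every $A$. It thus fixes all flags $\xi(x)$ and is scalar. Hence the bilinear form $B$ is symmetric or skew.

Two eigenvectors of $A$ are $B$-orthogonal unless the product of their eigenvalues is $1$. As $B$ is nondegenerate, it follows that $\xi^i(x)^\perp=\xi^{n-i}(x)$. If $n=2m+1$, then $B$ cannot be skew, and $\xi^m(x)$ is isotropic. So $B$ or $-B$ has signature $(m,m+1)$.

Let $n$ be even. Take a positive triangle of $j$ from Appendix~\ref{app:real}, with corner vectors $v_x:=v_{n-1,0,0}$, $v_y:=v_{0,n-1,0}$ and $v_z:=v_{0,0,n-1}$. By \eqref{eq:w}, $-v_z$ is a positive combination of the columns of $F^1$. All of these columns lie in $\xi^{n-1}(x)=v_x^\perp$, except for the last one, which is $v_y$. Thus $B(v_x,v_z)$ and $B(v_x,v_y)$ are nonzero and have opposite signs. The same holds after a cyclic permutation of $x,y,z$. If $B$ were symmetric, we would obtain three nonzero numbers with pairwise opposite signs. Hence $B$ is skew. \qed

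\begin{thebibliography}{99}

\bibitem{bg} P.~Barman and S.~Gupta. Dominating surface-group representations via Fock--Goncharov coordinates. Preprint, 2024.

\bibitem{bbfs} M.~Bestvina, K.~Bromberg, K.~Fujiwara, and J.~Souto. Shearing coordinates and convexity of length functions on Teichm\"uller space. \emph{American Journal of Mathematics}, 135:1449--1476, 2013.

\bibitem{bd} F.~Bonahon and G.~Dreyer. Parameterizing Hitchin components. \emph{Duke Mathematical Journal}, 163:2935--2975, 2014.

\bibitem{bl} M.~Bridgeman and F.~Labourie. Ghost polygons, Poisson bracket and convexity. Preprint, 2023.

\bibitem{daili} S.~Dai and Q.~Li. Domination results in $n$-Fuchsian fibers in the moduli space of Higgs bundles. \emph{Proceedings of the London Mathematical Society}, 124, 2022.

\bibitem{fg} V.~Fock and A.~Goncharov. Moduli spaces of local systems and higher Teichm\"uller theory. \emph{Publications Math\'ematiques de l'IH\'ES}, 103:1--211, 2006.

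\bibitem{gk} F.~R. Gantmacher and M.~G. Krein. \emph{Oscillation Matrices and Kernels and Small Vibrations of Mechanical Systems}. AMS Chelsea, 2002.

\bibitem{gs} C.~Grussler and R.~Sepulchre. Variation diminishing linear time-invariant systems. arXiv preprint, June 2020.

\bibitem{hitchin} N.~J. Hitchin. Lie groups and Teichm\"uller space. \emph{Topology}, 31:449--473, 1992.

\bibitem{kerckhoff} S.~P. Kerckhoff. The Nielsen realization problem. \emph{Annals of Mathematics}, 117:235--265, 1983.

\bibitem{kingman} J.~F.~C. Kingman. A convexity property of positive matrices. \emph{Quarterly Journal of Mathematics}, 12:283--284, 1961.

\bibitem{labourie} F.~Labourie. Anosov flows, surface groups and curves in projective space. \emph{Inventiones Mathematicae}, 165:51--114, 2006.

\bibitem{leezhang} G.-S. Lee and T.~Zhang. Collar lemma for Hitchin representations. \emph{Geometry \& Topology}, 21:2243--2280, 2017.

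\bibitem{rr} H.~Radjavi and P.~Rosenthal. \emph{Simultaneous Triangularization}. Springer, 2000.

\bibitem{tholozan} N.~Tholozan. Volume entropy of Hilbert metrics and length spectrum of Hitchin representations into $\mathrm{PSL}(3,\R)$. \emph{Duke Mathematical Journal}, 166:1377--1403, 2017.

\bibitem{wolpert} S.~A. Wolpert. Geodesic length functions and the Nielsen problem. \emph{Journal of Differential Geometry}, 25:275--296, 1987.

\end{thebibliography}

\end{document}
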